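# A Constant-Factor Approximation Algorithm for $H_\infty$ Model Reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Optimal $H_\infty$ model reduction asks for the stable system of order $r$ that is closest, in worst-case gain, to a given stable system. The guarantees known for polynomial-time methods exceed the optimal error by a factor that grows linearly, either in the original order or in $r$. This paper shows that an absolute constant factor is attainable in polynomial time, with no additional states. The result covers every stable system with one input or one output. It also covers matrix-valued systems of any size when the order counts the poles shared by all entries. We write the reduced model as a combination of scalar modes with free coefficients, take the modes from Megretski's quasi-convex relaxation, and refit the coefficients. This procedure was known to be within a factor $r+1$ of optimal. The constant factor follows from a new approximation theorem: for an analytic target, allowing the mirror images of a given set of poles improves the best uniform approximation by at most an absolute constant. No separation or stability margin is required of the poles.

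## 1 Introduction

Let $f(z)=\sum_{h\ge0}A_hz^h$ be the transfer function of a stable linear system, where $z$ is the lag operator. Replacing $f$ by a system $g$ of low order is a routine step in control, circuit simulation and filtering (Antoulas, 2005). The standard measure of the loss is the worst-case gain $\|f-g\|_\infty$, and the benchmark is

$$E_r(f)=\inf\big\{\|f-p/q\|_\infty:\ \deg p\le r,\ \deg q\le r,\ q\text{ scalar and zero-free on }|z|\le1\big\}.\tag{1.1}$$

If $f$ has one input or one output, (1.1) is the optimal error over all stable systems with at most $r$ states. A reduction method should meet three requirements:

- **(I1) Order:** The output is stable and has order at most $r$.
- **(I2) Efficiency:** The running time is polynomial in the size of the input.
- **(I3) Accuracy:** The error is at most a fixed multiple of $E_r(f)$, whatever the system and the order.

Problem (1.1) is nonconvex, and no polynomial-time algorithm is known to solve it exactly. The classical methods rely on the Hankel singular values $\sigma_1\ge\dots\ge\sigma_n$ of a system of order $n$. Hankel-norm approximation (Adamjan, Arov and Krein, 1971; Glover, 1984) has error at most $\sum_{j>r}\sigma_j$, and balanced truncation has error at most twice this sum (Enns, 1984; Glover, 1984). Since $E_r(f)\ge\sigma_{r+1}$, these methods are within factors $n-r$ and $2(n-r)$ of optimal. They meet (I1) and (I2), but their guarantees fall short of (I3).

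An alternative is the quasi-convex relaxation of Megretski (2006) and Sou, Megretski and Daniel (2008); see also Sootla (2013). It approximates $f$ by a noncausal rational function whose poles come in mirror-image pairs, keeps the stable poles, and refits the numerator. For scalar systems its error is at most $(r+1)E_r(f)$. Iterative convex methods continue to be developed (e.g., Yeğin, Özbay and Vyhlídal, 2026). To our knowledge, however, $r+1$ remains the best polynomial-time guarantee that does not involve $n$, and it has been open whether (I1)–(I3) can be met together. Two problems stand in the way:

- **(P1) Accumulation of errors:** The anticausal part of the relaxed solution is controlled only in Hankel norm. Converting this into a uniform bound can cost one unit of error for each pole.
- **(P2) Arbitrary pole geometry:** The poles may repeat, cluster, or approach the unit circle at many different rates. Estimates that depend on their separation are therefore of no use.

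The partial-fraction form of a reduced model resembles the parameterization that Zheng (2022) introduced for infinite-order vector autoregressions,

$$A_h=\sum_{k}\ell_{h,k}(\omega)\,G_k\qquad\text{for }h\ge1.\tag{1.2}$$

The scalar sequences $\ell_{\cdot,k}(\omega)$ carry all the temporal structure, and the matrices $G_k$ are free parameters that enter linearly. Zheng uses this separation for sparse estimation. Here it has two consequences:

- **(D1) Only the modes need to be found.** For fixed $\omega$, the best approximation is a distance to a linear space. It can be computed by convex optimization and bounded by duality, so the anticausal part never has to be small.
- **(D2) The analysis is scalar.** All entries share the same modes. Hence scalar test functions suffice, and the bounds do not depend on the numbers of inputs and outputs.

The contributions of this paper are as follows:

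- **(i)** For every choice of modes, the best causal approximation of an analytic function is within an absolute constant of the best approximation that may also use the mirrored modes (Theorem 1). This overcomes (P1) and (P2).
- **(ii)** Consequently, the gap of Megretski's relaxation is bounded by an absolute constant in place of $r+1$ (Theorem 2).
- **(iii)** A deterministic algorithm meets (I1)–(I3) in the bit model of computation (Theorem 3).

The relaxation and the refitting step are due to the authors cited above. The new results are the guarantees.

Section 2 describes the procedure, Section 3 states the guarantees, and Section 4 discusses what remains open. The implementation and all proofs are given in the supplementary material.

Throughout, $\mathbb D$ is the open unit disc, $\mathbb T$ is the unit circle, and $dA$ is area measure. We let $X$ be a finite-dimensional complex normed space with dual $X^*$. The main example is a space of matrices with the operator norm. For $g:\mathbb T\to X$, put $\|g\|_\infty=\sup_{\mathbb T}\|g\|$, and let $\operatorname{dist}$ denote distance in this norm. Let $\mathcal A(X)$ be the set of continuous functions $\overline{\mathbb D}\to X$ that are analytic in $\mathbb D$. A trigonometric polynomial of degree at most $r$ is a sum $\sum_{|j|\le r}c_j\zeta^j$. Coefficients in (1.1) may be complex. Continuous-time systems are covered by the substitution $z=(1-s)/(1+s)$, which preserves order, stability and norm.

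## 2 Proposed approach

### 2.1 Motivation: Separating modes from coefficients

For $\omega=(\omega_1,\dots,\omega_r)\in\mathbb D^r$, define

$$q_\omega(z)=\prod_{k=1}^r(1-\omega_kz),\qquad B_\omega(z)=\prod_{k=1}^r\frac{z-\bar\omega_k}{1-\omega_kz},$$

$$\mathcal R_\omega(X)=\{p/q_\omega:\ p\text{ is an $X$-valued polynomial with }\deg p\le r\}.$$

If the $\omega_k$ are distinct and nonzero, partial fractions show that $\mathcal R_\omega(X)$ consists of the functions with arbitrary $A_0$ and with $A_h=\sum_k\omega_k^hG_k$ for $h\ge1$, where the $G_k\in X$ are arbitrary. Zero modes contribute individual lags, and repeated modes contribute sequences $h^j\omega_k^h$. Thus $\mathcal R_\omega(X)$ is the class (1.2) with repeated modes allowed, and

$$E_r(f)=\inf_{\omega\in\mathbb D^r}\operatorname{dist}\big(f,\mathcal R_\omega(X)\big).\tag{2.1}$$

All the nonconvexity lies in the choice of $\omega$.

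### 2.2 Relaxation and refitting

Enlarge $\mathcal R_\omega(X)$ to the following space of functions on $\mathbb T$:

$$\mathcal S_\omega(X)=\{b/|q_\omega|^2:\ b\text{ is an $X$-valued trigonometric polynomial of degree at most }r\}.$$

Its members may have poles at the mirror points $\bar\omega_k$ as well as at $1/\omega_k$. Define

$$\gamma_r(f)=\inf_{\omega\in\mathbb D^r}\operatorname{dist}\big(f,\mathcal S_\omega(X)\big).$$

The next proposition is the observation behind the method of Megretski (2006) and Sou et al. (2008).

**Proposition 1.** *We have $\gamma_r(f)\le E_r(f)$. Moreover, $\gamma_r(f)$ is the infimum of those $\gamma$ for which there exist trigonometric polynomials $a$ (scalar) and $b$ ($X$-valued), of degree at most $r$, such that*

$$a>0\quad\text{and}\quad\|fa-b\|\le\gamma a\qquad\text{on }\mathbb T.\tag{2.2}$$

*For fixed $\gamma$, the solutions $(a,b)$ of (2.2) form a convex set.*

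This leads to a procedure with three steps:

1. Find a solution $(a,b)$ of (2.2) with $\gamma$ nearly minimal.
2. Factor $a=c|q_\omega|^2$ with $c>0$ and $\omega\in\mathbb D^r$. Keep $\omega$ and discard $b$.
3. Minimize $\|f-g\|_\infty$ over $g\in\mathcal R_\omega(X)$.

**Remark 1.** Step 3 uses the freedom of the coefficients in (1.2), and deleting the anticausal part of $b/a$ is not a substitute for it. For example, take $f=0$, $\omega=0$ and $b/a=\sum_{h=1}^r(\zeta^h-\zeta^{-h})/h$. This function is bounded by $4$, while its causal part exceeds $\log r$ at $\zeta=1$.

**Remark 2.** Multiplication by $B_\omega$ maps $\mathcal S_\omega(X)$ isometrically onto the space in which every mode is doubled. For distinct nonzero modes, that space is spanned by constants, the modes and their derivatives. This is the dictionary with which Zheng (2022, Proposition 2) linearizes (1.2). The constants there depend on the number of modes, their separation and their distance from $\mathbb T$. In view of (P2), we need estimates that depend on none of these.

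## 3 Approximation guarantees

### 3.1 Error bound for fixed modes

By duality, $\operatorname{dist}(f,\mathcal R_\omega(X))$ is determined by the measures that annihilate $\mathcal R_\omega(X)$. The main task is to bound their Cauchy transforms. For an $X^*$-valued measure $\mu$ on $\mathbb T$, with total variation $\|\mu\|$, and a positive measure $\sigma$ on $\mathbb D$, put

$$\Phi_\mu(\lambda)=\int_{\mathbb T}\frac{d\mu(\zeta)}{\zeta-\lambda},\qquad
\|\sigma\|_{\rm C}=\sup_{\lambda\in\mathbb D}\int\frac{1-|\lambda|^2}{|1-\bar\lambda z|^2}\,d\sigma(z).$$

The second quantity is the Carleson norm of $\sigma$.

**Proposition 2.** *Let $r\ge1$ and $\omega\in\mathbb D^r$. Suppose that $\int u\,d\mu=0$ for all $u\in\mathcal R_\omega(\mathbb C)$. Then every finite positive measure $\sigma$ carried by $\{z\in\mathbb D:|B_\omega(z)|\le1/2\}$ satisfies*

$$\int\|\Phi_\mu\|\,d\sigma\le2^{105}\,\|\sigma\|_{\rm C}\,\|\mu\|.$$

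The hypothesis on $\mu$ is essential. Take $\omega_k=1-2^{-k}$, $\sigma=\sum_{k\le r}2^{-k}\delta_{\omega_k}$ and $\mu=\delta_1$. The Carleson norm stays bounded, but the left side equals $r$. This is the accumulation described in (P1).

**Theorem 1.** *There is an absolute constant $C_0\ge1$ such that, for every $X$, every $r\ge0$, every $\omega\in\mathbb D^r$ and every $f\in\mathcal A(X)$,*

$$\operatorname{dist}\big(f,\mathcal R_\omega(X)\big)\le C_0\operatorname{dist}\big(f,\mathcal S_\omega(X)\big).$$

When $\omega=0$, Theorem 1 compares analytic with trigonometric polynomials and follows from de la Vallée Poussin means. The closest earlier result for nonzero modes is due to Vinogradov (1983), building on Jones (1983). For an interpolating sequence, it solves bounded interpolation problems by functions whose poles are the reflected nodes, taken twice. Its constant depends on the separation of the sequence. Theorem 1 allows arbitrary modes and has no such dependence.

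**Remark 3.** The proof of Proposition 2 follows Jones's method of attaching a damping factor to each point and summing a telescoping series. The difficulty is that the product of all these factors must remain in $\mathcal R_\omega(\mathbb C)$, so each point needs its own supply of poles. The given poles need not admit such a division. We therefore replace $B_\omega$ by a random Frostman shift, which changes the space only by a known multiplier, and distribute the zeros of the shift at random among the points. Frostman shifts and the multiplier (Crofoot, 1994) are classical. The random allocation is, as far as we know, new.

### 3.2 Constant-factor model reduction

**Theorem 2.** *Let $f\in\mathcal A(X)$. For any solution of (2.2) at level $\gamma$, Steps 2 and 3 give a stable model of order at most $r$ with error at most $C_0\gamma$. In particular,*

$$\gamma_r(f)\le E_r(f)\le C_0\,\gamma_r(f).$$

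For the computational statement, let $X$ be the space of $m\times m'$ matrices with the operator norm. The input is $r$ together with $f=F/d$, where $F$ is a matrix polynomial and $d$ is a scalar polynomial with no zeros in $\overline{\mathbb D}$. Both have rational coefficients, listed in binary.

**Theorem 3.** *A deterministic polynomial-time algorithm returns a matrix polynomial $p$ and a scalar polynomial $q$, with rational coefficients and degrees at most $r$, such that $q$ has no zeros in $\overline{\mathbb D}$ and*

$$\|f-p/q\|_\infty\le2C_0\,E_r(f).$$

If $\min(m,m')=1$, the output has at most $r$ states and its error is within $2C_0$ of that of every stable system with $r$ states. Thus (I1)–(I3) hold together.

**Remark 4.** For general $m$ and $m'$, every stable system with $r$ states is admissible in (1.1), so the same error comparison holds. The output has $r$ shared modes and hence at most $r\min(m,m')$ states.

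**Remark 5.** One may require the output $g$ to satisfy $g(0)=f(0)$, as is needed for an autoregressive filter with $A_0=0$. Adding the constant $f(0)-g(0)$ to $g$ preserves the order and, by the maximum principle, at most doubles the error.

## 4 Conclusion and discussion

This paper shows that optimal $H_\infty$ model reduction admits a polynomial-time constant-factor approximation for systems with one input or one output, and for matrix-valued models with shared modes. Once the coefficients are treated as free parameters, the modes supplied by a convex relaxation are always good enough.

The result has two limitations. First, our value of $C_0$ is very large, and we have not tried to reduce it. The theorem rules out any growth of the gap with the order, but at practical orders $r+1$ is still the better numerical bound. Second, we do not obtain exactly $r$ states when there are several inputs and several outputs. That case appears to require a relaxation with matrix denominators. We also leave open whether a factor $1+\varepsilon$ is attainable in polynomial time.

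---

# Supplementary Material

Section S1 gives the implementation and derives Theorem 3 from Theorem 2. Section S2 proves Propositions 1 and 2 and Theorems 1 and 2. Section S3 proves the auxiliary lemmas.

## S1 Algorithm and implementation

### S1.1 Initialization

Normalize $d(0)=1$, and let $n=\max(\deg F,\deg d)$. If $r\ge n$, return $f$. Assume from now on that $r<n$, and write $E=E_r(f)$. For a polynomial, $\|\cdot\|_1$ is the sum of the moduli of its coefficients.

*An upper bound.* The polynomial $d$ and its reversal $d^\#$ are coprime, because their zeros lie on opposite sides of $\mathbb T$. Solve $Ud+Vd^\#=1$ over $\mathbb Q[z]$. Since $|d^\#|=|d|$ on $\mathbb T$, we get $|d|\ge1/(\|U\|_1+\|V\|_1)$ on $\mathbb T$, and hence on $\overline{\mathbb D}$. So we can compute a rational $\Lambda\ge1$ that bounds both $\|f\|_\infty$ and $\|f'\|_\infty$.

*A lower bound.* For scalar polynomials $q$ of degree at most $r$, let $Hq$ be the list of all entries of the coefficients of $z^{r+1},\dots,z^{r+n}$ in $qf$. The linear map $H$ has a rational matrix.

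Suppose that $Hq=0$ for some $q\ne0$, which we may take rational. The product $d\cdot qf=qF$ has degree at most $r+n$. Induction on the index then shows that all coefficients of $qf$ beyond $z^r$ vanish. After common factors are cancelled, $f=(qf)/q$ is itself admissible in (1.1), and we return it.

Otherwise, a rational left inverse of $H$ gives a rational $\eta>0$ with $\max|Hq|\ge\eta\|q\|_1$ for all complex $q$. If $g=p/q$ is admissible, then $qg$ has degree at most $r$, so

$$\max|Hq|\le\|q(f-g)\|_\infty\le\|q\|_1\|f-g\|_\infty.$$

Hence $E\ge\eta$. Set

$$\epsilon=\frac{\min(\eta,1)}5,\qquad\rho=1-\frac{\epsilon}{4\Lambda},\qquad\delta=\frac{(1-\rho)^{2r}}2.$$

All these numbers have polynomial bit length.

### S1.2 Proof of Theorem 3

*Step 1: The relaxation.* For $\gamma\in[0,\Lambda]$, let $\mathcal K_\gamma$ be the set of solutions $(a,b)$ of (2.2) that have real coefficients and satisfy $\delta\le a\le1/\delta$ on $\mathbb T$. This set is convex, and $\|b\|_\infty\le2\Lambda/\delta$ on it.

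We claim that $\mathcal K_\gamma$ contains a ball of radius $2^{-\mathrm{poly}}$ whenever $\gamma\ge E+\epsilon$. Choose an admissible $p/q$ with $q(0)=1$ and error at most $E+\epsilon/4$. Put $p_\rho(z)=p(\rho z)$ and $q_\rho(z)=q(\rho z)$. The maximum principle and the bound on $f'$ give

$$\|f-p_\rho/q_\rho\|_\infty\le E+\epsilon/2.$$

Also $(1-\rho)^r\le|q_\rho|\le2^r$ on $\mathbb T$. Hence $a=|q_\rho|^2$ and $b=p_\rho\overline{q_\rho}$ satisfy

$$2\delta\le a\le1/(2\delta),\qquad\|fa-b\|\le\gamma a-\epsilon\delta.$$

Since $f$ has real coefficients, these inequalities persist when all coefficients of $a$ and $b$ are conjugated. By convexity they persist when we take real parts of the coefficients. Any perturbation of $a$ and $b$ of uniform size at most $\epsilon\delta/(2\Lambda+1)$ then stays in $\mathcal K_\gamma$. This proves the claim.

The set $\mathcal K_\gamma$ has a polynomial-time separation oracle. Write $\zeta=(1+it)/(1-it)$ with $t$ real. The bounds on $a$ are univariate rational inequalities in $t$. Given these bounds, the remaining constraint says that $\gamma^2a^2I-(fa-b)^*(fa-b)$ is positive semidefinite. Equivalently, every elementary symmetric function of its eigenvalues is nonnegative, and these are rational functions of $t$ computable in polynomial time.

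Real root isolation (Basu, Pollack and Roy, 2006) either verifies all the inequalities or finds a rational $t$ of polynomial length at which one fails. At that point, either a linear bound on $a$ fails, or

$$\begin{pmatrix}\gamma aI&fa-b\\(fa-b)^*&\gamma aI\end{pmatrix}$$

is not positive semidefinite. In the second case, Gaussian elimination gives a vector on which this Hermitian form is negative. The form is linear in $(a,b)$, so we obtain a separating hyperplane.

The ellipsoid method (Grötschel, Lovász and Schrijver, 1988, Theorem 3.2.1) therefore runs in polynomial time. It either finds a point of $\mathcal K_\gamma$ or shows that the volume of $\mathcal K_\gamma$ is smaller than that of the ball above. In the second case $\gamma<E+\epsilon$. Since $(1,0)\in\mathcal K_\Lambda$, bisection on $[0,\Lambda]$ produces a point $(a,b)\in\mathcal K_\gamma$ with

$$\gamma\le E+2\epsilon.$$

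*Step 2: The modes.* Write $a=c|q_\omega|^2$, where $q_\omega$ has real coefficients. The constant $c$ is the geometric mean of $a$ over $\mathbb T$, so $c\le1/\delta$. It follows that $|q_\omega|\ge\delta$ on $\overline{\mathbb D}$, and hence $1-|\omega_k|\ge2^{-r}\delta$ for every $k$.

The $\omega_k$ are the zeros of $z^ra(z)$ in $\mathbb D$. They can thus be identified and approximated to polynomially many bits in polynomial time (Pan, 2002). This yields a polynomial $q$ with rational coefficients and degree at most $r$ such that $\|q-q_\omega\|_\infty\le\epsilon\delta/(4\Lambda)$. On $\overline{\mathbb D}$ we then have $|q|\ge\delta/2$ and $|q_\omega/q-1|\le\epsilon/(2\Lambda)$.

Let $p_0/q_\omega$ be a best approximation of $f$ from $\mathcal R_\omega(X)$. Its norm is at most $2\Lambda$, and its error is at most $C_0\gamma$ by Theorem 2. Therefore

$$\|f-p_0/q\|_\infty\le C_0\gamma+\epsilon.$$

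*Step 3: The coefficients.* Minimize the convex function $p\mapsto\|f-p/q\|_\infty$ over $\deg p\le r$. As in Step 1, real coefficients suffice. The same type of separation oracle applies. Since $|q|\ge\delta/2$, every sublevel set at least $\epsilon$ above the minimum contains a ball of radius $2^{-\mathrm{poly}}$. Bisection therefore finds a rational $p$ within $2\epsilon$ of the minimum. Its error is at most

$$C_0(E+2\epsilon)+3\epsilon\le C_0(E+5\epsilon)\le2C_0E.\qquad\square$$

## S2 Proofs of Propositions 1 and 2 and Theorems 1 and 2

### S2.1 Notations

For $\lambda,z\in\mathbb D$, put

$$\varphi_\lambda(z)=\frac{z-\lambda}{1-\bar\lambda z},\qquad k_\lambda(z)=\frac{1-|\lambda|^2}{1-\bar\lambda z},$$

$$\kappa(\lambda,z)=1-|\varphi_\lambda(z)|^2=\frac{(1-|\lambda|^2)(1-|z|^2)}{|1-\bar\lambda z|^2}.$$

The function $\kappa$ is symmetric. On $\mathbb T$ we have $|k_\lambda(\zeta)|=(1-|\lambda|^2)/|\zeta-\lambda|\le2$.

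A Blaschke product of degree $n\ge0$ is a function $\Theta=c\prod_{j=1}^n\varphi_{z_j}$ with $|c|=1$. For such $\Theta$, write

$$q_\Theta=\prod_{j=1}^n(1-\bar z_jz),\qquad q_\Theta^\#=\prod_{j=1}^n(z-z_j),\qquad\mathcal R[\Theta]=\{p/q_\Theta:\deg p\le n\},$$

where $p$ is scalar. Thus $\mathcal R[B_\omega]=\mathcal R_\omega(\mathbb C)$.

For a Blaschke product $B$ of degree $r\ge1$ and $\alpha\in\mathbb D$, the Frostman shift is $B^\alpha=\varphi_\alpha\circ B$. It is a Blaschke product of degree $r$, and its zeros are the solutions of $B(z)=\alpha$.

We call a finite list $\lambda_1,\dots,\lambda_n\in\mathbb D$ *sparse* if $\sum_{j\ne i}\kappa(\lambda_i,\lambda_j)\le2$ for every $i$.

### S2.2 Preliminary results

The first lemma collects standard algebraic facts.

**Lemma S1 (Spaces with prescribed poles).** *Let $\Theta$ and $\Theta'$ be finite Blaschke products, and let $\lambda\in\mathbb D$.*

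1. *$\mathcal R[\Theta]$ contains the constants, and $\mathcal R[\Theta]\cdot\mathcal R[\Theta']\subset\mathcal R[\Theta\Theta']$.*
2. *If $M\in\mathcal R[\Theta]$, then $(M(z)-M(\lambda))/(z-\lambda)\in\mathcal R[\Theta]$.*
3. *The function $k_\lambda\cdot(1-\overline{\Theta(\lambda)}\Theta)$ belongs to $\mathcal R[\Theta]$.*
4. *If $u\in\mathcal R[\Theta]$ and $\|u\|_\infty<1$, then some $N\in\mathcal R[\Theta]$ has no zeros in $\overline{\mathbb D}$ and satisfies $|N|^2=1-|u|^2$ on $\mathbb T$.*
5. *If $B$ has positive degree and $\alpha\in\mathbb D$, then $(1-\bar\alpha B)\,\mathcal R[B^\alpha]=\mathcal R[B]$.*

The second lemma is Carleson's (1962) construction from the proof of the corona theorem. We quote it from Garnett (2007, Theorem VIII.5.1), with threshold $1/2$. The Carleson condition is written in its equivalent invariant form (Garnett, 2007, Lemma VI.3.3).

**Lemma S2 (Carleson).** *There are absolute constants $\varepsilon_0>0$ and $A_0<\infty$ with the following property. For every analytic $B:\mathbb D\to\overline{\mathbb D}$, there is $\chi\in C^\infty(\mathbb D)$ such that $\chi=1$ where $|B|\ge1/2$, $\chi=0$ where $|B|<\varepsilon_0$, and the measure $|\bar\partial\chi|\,dA$ has Carleson norm at most $A_0$.*

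The third lemma adapts the construction of Jones (1983) and Vinogradov (1983). Each point now draws its damping factor from its own Blaschke product, whose zeros may be far from that point.

**Lemma S3 (Damping).** *Let $\lambda_1,\dots,\lambda_n$ be sparse. Let $\Theta_1,\dots,\Theta_n$ be finite Blaschke products, and put $Y_i=1-|\Theta_i(\lambda_i)|^2$. Then there are $M_1,\dots,M_n\in\mathcal R[\Theta_1\cdots\Theta_n]$ such that $|M_i(\lambda_i)|\ge Y_i/2$ for every $i$ and, on $\mathbb T$,*

$$\sum_iY_i\,|k_{\lambda_i}|\,|M_i|\le128,\qquad\sum_i|M_i|^2\le64.$$

The fourth lemma supplies these Blaschke products.

**Lemma S4 (Random allocation of zeros).** *Let $B$ be a finite Blaschke product of positive degree. Let $\lambda_1,\dots,\lambda_n$ be sparse, with $|B(\lambda_i)|\le1/2$ for every $i$. Then there are a random $\alpha\in\mathbb D$ and a random factorization $B^\alpha=\Theta_0\Theta_1\cdots\Theta_n$ into Blaschke products such that*

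$$\mathbb E\big[1-|\Theta_i(\lambda_i)|^2\big]\ge2^{-47}\qquad\text{for }1\le i\le n.$$

### S2.3 Proof of Proposition 1

On $\mathbb T$ we have $p/q_\omega=p\,\overline{q_\omega}/|q_\omega|^2$, and $p\,\overline{q_\omega}$ is a trigonometric polynomial of degree at most $r$. Hence $\mathcal R_\omega(X)\subset\mathcal S_\omega(X)$, and (2.1) gives $\gamma_r(f)\le E_r(f)$.

By the Fejér–Riesz theorem, the strictly positive trigonometric polynomials of degree at most $r$ are exactly the functions $c|q_\omega|^2$ with $c>0$ and $\omega\in\mathbb D^r$. Condition (2.2) says that $\|f-b/a\|_\infty\le\gamma$, which proves the second assertion. Finally, $\|fa-b\|-\gamma a$ is convex in $(a,b)$ at each point of $\mathbb T$. $\square$

### S2.4 Proof of Proposition 2

Write $B=B_\omega$ and $\Phi=\Phi_\mu$, and let $|\mu|$ be the variation of $\mu$. By Lemma S1(2) and the hypothesis on $\mu$,

$$M(\lambda)\Phi(\lambda)=\int_{\mathbb T}\frac{M(\zeta)}{\zeta-\lambda}\,d\mu(\zeta)\qquad\text{for all }M\in\mathcal R[B],\ \lambda\in\mathbb D.\tag{S1}$$

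*Sparse lists.* We first show that every sparse list in $\{|B|\le1/2\}$ satisfies

$$\sum_i(1-|\lambda_i|^2)\,\|\Phi(\lambda_i)\|\le2^{104}\|\mu\|.\tag{S2}$$

Fix an outcome of the factorization in Lemma S4. Let $Y_i$ and $M_i$ be given by Lemma S3 for $\Theta_1,\dots,\Theta_n$. By Lemma S1(1), $M_i\in\mathcal R[B^\alpha]$. By Lemma S1(5), the function $M=(1-\bar\alpha B)M_i$ belongs to $\mathcal R[B]$.

Since $|B(\lambda_i)|\le1/2$, we have $|M(\lambda_i)|\ge Y_i/4$. Also $|M|\le2|M_i|$ on $\mathbb T$. So (S1) gives

$$\frac{Y_i}4\,(1-|\lambda_i|^2)\,\|\Phi(\lambda_i)\|\le2\int_{\mathbb T}|k_{\lambda_i}|\,|M_i|\,d|\mu|.$$

Multiply by $4Y_i$, sum over $i$, and apply Lemma S3:

$$\sum_iY_i^2\,(1-|\lambda_i|^2)\,\|\Phi(\lambda_i)\|\le2^{10}\|\mu\|.$$

This holds for every outcome. Since $\mathbb EY_i^2\ge(\mathbb EY_i)^2\ge2^{-94}$, taking expectations proves (S2).

*General measures.* We may assume that $\sigma\ne0$ and, by scaling, that $\|\sigma\|_{\rm C}=1$. The set $\{|B|\le1/2\}$ is compact in $\mathbb D$, so the measure $d\tau=d\sigma/(1-|z|^2)$ has finite mass $T>0$. Moreover, $\int\kappa(\lambda,z)\,d\tau(z)\le1$ for every $\lambda\in\mathbb D$.

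Draw $n=\lceil T\rceil$ independent points $\lambda_1,\dots,\lambda_n$ from $\tau/T$. Then

$$\mathbb E\Big[\sum_{j\ne i}\kappa(\lambda_i,\lambda_j)\ \Big|\ \lambda_i\Big]\le\frac{n-1}T\le1.$$

Keep $\lambda_i$ if $\sum_{j\ne i}\kappa(\lambda_i,\lambda_j)\le2$. By Markov's inequality, this has conditional probability at least $1/2$ given $\lambda_i$. The kept points form a sparse list. Apply (S2) to this list and take expectations:

$$2^{104}\|\mu\|\ge\frac n{2T}\int(1-|z|^2)\,\|\Phi\|\,d\tau\ge\frac12\int\|\Phi\|\,d\sigma.\qquad\square$$

### S2.5 Proof of Theorem 1

For $r=0$ the two spaces coincide, so let $r\ge1$. Write $B=B_\omega$, $q=q_\omega$ and $q^\#=\prod_k(z-\bar\omega_k)$, so that $B=q^\#/q$. Let $s\in\mathcal S_\omega(X)$, and put $\gamma=\|f-s\|_\infty$.

*Decomposition.* On $\mathbb T$ we have $\bar q=\zeta^{-r}q^\#$. Hence $s$ extends to a rational function $P/(qq^\#)$ with $\deg P\le2r$. The polynomials $q$ and $q^\#$ are coprime, and $q^\#$ has degree exactly $r$. Therefore

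$$s=s_++s_-,\qquad s_+\in\mathcal R_\omega(X),\qquad s_-=p_-/q^\#\quad\text{with }\deg p_-<r.$$

The function $\psi=B(s-f)=P/q^2-Bf$ belongs to $\mathcal A(X)$. By the maximum principle, $\|\psi\|\le\gamma$ on $\overline{\mathbb D}$. Moreover,

$$\psi/B=s_-+h,\qquad\text{where }h=s_+-f\text{ is analytic in }\mathbb D.$$

*An integral formula for $s_-$.* Take $\chi$ from Lemma S2. It equals $1$ near $\mathbb T$, and we extend it by $1$ outside $\mathbb D$. The function $\chi s_-$ is smooth on $\mathbb C$, since $\chi$ vanishes near the poles of $s_-$, and it tends to zero at infinity. The Cauchy–Pompeiu formula gives, for $\zeta\in\mathbb T$,

$$s_-(\zeta)=\frac1\pi\int_{\mathbb D}\frac{s_-(\lambda)\,\bar\partial\chi(\lambda)}{\zeta-\lambda}\,dA(\lambda).$$

The same integral with $h$ in place of $s_-$ vanishes. Indeed, its integrand is the $\bar\partial$-derivative of $(\chi(\lambda)-1)h(\lambda)/(\zeta-\lambda)$, which is smooth and compactly supported in $\mathbb D$. Consequently,

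$$s_-(\zeta)=\frac1\pi\int_{\mathbb D}\frac{\psi(\lambda)}{B(\lambda)}\,\frac{\bar\partial\chi(\lambda)}{\zeta-\lambda}\,dA(\lambda).\tag{S3}$$

The function $\bar\partial\chi$ is supported in $\{\varepsilon_0\le|B|\le1/2\}$.

*Duality.* By the Hahn–Banach and Riesz theorems, there is an $X^*$-valued measure $\mu$ with $\|\mu\|\le1$ that annihilates $\mathcal R_\omega(X)$ and satisfies

$$\operatorname{dist}\big(f,\mathcal R_\omega(X)\big)=\Big|\int\langle f,d\mu\rangle\Big|.$$

In particular, $\int u\,d\mu=0$ for all $u\in\mathcal R_\omega(\mathbb C)$. Since $\mu$ annihilates $s_+$,

$$\Big|\int\langle f,d\mu\rangle\Big|\le\gamma+\Big|\int\langle s_-,d\mu\rangle\Big|.$$

Insert (S3) and use Fubini's theorem. Then apply Proposition 2 with $d\sigma=|\bar\partial\chi|\,dA$:

$$\Big|\int\langle s_-,d\mu\rangle\Big|\le\frac{\gamma}{\pi\varepsilon_0}\int\|\Phi_\mu\|\,|\bar\partial\chi|\,dA\le\frac{2^{105}A_0}{\pi\varepsilon_0}\,\gamma.$$

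Taking the infimum over $s$ proves the theorem with $C_0=1+2^{105}A_0/(\pi\varepsilon_0)$. $\square$

### S2.6 Proof of Theorem 2

If $(a,b)$ solves (2.2) and $a=c|q_\omega|^2$, then $b/a\in\mathcal S_\omega(X)$ and $\|f-b/a\|_\infty\le\gamma$. Theorem 1 gives $\operatorname{dist}(f,\mathcal R_\omega(X))\le C_0\gamma$. This distance is attained in Step 3, because the space is finite-dimensional. The two displayed inequalities of the theorem now follow from Proposition 1 and (2.1). $\square$

## S3 Proofs of auxiliary lemmas

### S3.1 Proof of Lemma S1

Let $\Theta$ have degree $n$, and write $q=q_\Theta$ and $q^\#=q_\Theta^\#$. Then $q^\#(z)=z^n\overline{q(1/\bar z)}$.

(1) We have $1=q/q$. Under multiplication, the denominators multiply and the degree bounds add.

(2) If $M=p/q$, then the polynomial $p-M(\lambda)q$ is divisible by $z-\lambda$.

(3) We have

$$1-\overline{\Theta(\lambda)}\Theta(z)=\frac{\overline{q(\lambda)}\,q(z)-\overline{q^\#(\lambda)}\,q^\#(z)}{\overline{q(\lambda)}\,q(z)}.$$

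The numerator has degree at most $n$. If $\lambda\ne0$, it vanishes at $z=1/\bar\lambda$ by the reflection formula above. So it is divisible by $1-\bar\lambda z$ for every $\lambda\in\mathbb D$.

(4) Write $u=p/q$. The function $|q|^2-|p|^2$ is a strictly positive trigonometric polynomial of degree at most $n$. By the Fejér–Riesz theorem, it equals $|p_1|^2$ for a polynomial $p_1$ of degree at most $n$ with no zeros in $\overline{\mathbb D}$. Take $N=p_1/q$.

(5) Write $B=c\,q_B^\#/q_B$, with degree $r$. Then

$$B^\alpha=\frac{c\,q_B^\#-\alpha q_B}{q_B-\bar\alpha c\,q_B^\#}.$$

The numerator has degree $r$, and its zeros are the $r$ zeros of $B^\alpha$. The denominator is $c$ times the reflection of the numerator, so it is a nonzero constant multiple of $q_{B^\alpha}$. The denominator also equals $(1-\bar\alpha B)q_B$. Hence $(1-\bar\alpha B)/q_{B^\alpha}$ is a nonzero constant multiple of $1/q_B$. $\square$

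### S3.2 Proof of Lemma S3

Order the points so that $|\lambda_1|\le\dots\le|\lambda_n|$, and write $k_i=k_{\lambda_i}$. Define

$$u_i=k_i\cdot\big(1-\overline{\Theta_i(\lambda_i)}\,\Theta_i\big).$$

By Lemma S1(3), $u_i\in\mathcal R[\Theta_i]$, and $u_i(\lambda_i)=Y_i$. Since $1-|\Theta_i(\lambda_i)|\ge Y_i/2$, we have

$$\tfrac12Y_i|k_i|\le|u_i|\le2|k_i|\le4\qquad\text{on }\mathbb T.\tag{S4}$$

By Lemma S1(4), there is $N_i\in\mathcal R[\Theta_i]$, with no zeros in $\overline{\mathbb D}$, such that

$$|N_i|^2=1-|u_i|^2/32\in[1/2,1]\qquad\text{on }\mathbb T.$$

Set $M_i=u_i\prod_{j>i}N_j$. Each $\Theta_j$ is used at most once, so $M_i\in\mathcal R[\Theta_1\cdots\Theta_n]$ by Lemma S1(1).

*Lower bound at $\lambda_i$.* We have $\log(1-x)\ge-2x$ for $0\le x\le1/2$. Together with (S4), this gives, on $\mathbb T$,

$$\log|N_j|\ge-\frac{|u_j|^2}{32}\ge-\frac{|k_j|^2}8=-\frac{1-|\lambda_j|^2}8\operatorname{Re}\frac{1+\bar\lambda_j\zeta}{1-\bar\lambda_j\zeta}.$$

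The first and last expressions extend harmonically to $\mathbb D$, so the inequality between them holds at $\lambda_i$. For $j>i$ we have $1-|\lambda_i\lambda_j|^2\le1-|\lambda_i|^4\le2(1-|\lambda_i|^2)$. Hence

$$\log|N_j(\lambda_i)|\ge-\frac{(1-|\lambda_j|^2)(1-|\lambda_i\lambda_j|^2)}{8\,|1-\bar\lambda_j\lambda_i|^2}\ge-\frac{\kappa(\lambda_i,\lambda_j)}4.$$

Since the list is sparse, $|M_i(\lambda_i)|\ge e^{-1/2}Y_i\ge Y_i/2$.

*Upper bounds on $\mathbb T$.* We have $1-|N_i|\ge(1-|N_i|^2)/2=|u_i|^2/64$. The following sum therefore telescopes:

$$\sum_i|u_i|\,|M_i|\le64\sum_i(1-|N_i|)\prod_{j>i}|N_j|=64\Big(1-\prod_j|N_j|\Big)\le64.$$

The two claimed bounds follow from $Y_i|k_i|\le2|u_i|$ and $|M_i|\le|u_i|$. $\square$

### S3.3 Proof of Lemma S4

*The allocation.* Apply Lemma S3 with $\Theta_i=\varphi_{\lambda_i}$, for which $Y_i=1$, and divide the resulting functions by $8$. This gives functions $h_1,\dots,h_n$, analytic near $\overline{\mathbb D}$, such that

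$$|h_i(\lambda_i)|\ge2^{-4},\qquad\sum_i|h_i|^2\le1\quad\text{on }\overline{\mathbb D}.$$

The second inequality passes from $\mathbb T$ to $\mathbb D$ by subharmonicity.

Draw $\alpha$ uniformly from $\mathbb D$. Given $\alpha$, assign the zeros of $B^\alpha$, counted with multiplicity, independently. A zero $z$ goes to the index $i\ge1$ with probability $|h_i(z)|^2$, and to the index $0$ with the remaining probability. Let $\Theta_i$ be the product of the factors $\varphi_z$ assigned to $i$, and absorb the unimodular constant into $\Theta_0$.

Fix $i\ge1$, and put

$$Y=1-|\Theta_i(\lambda_i)|^2,\qquad S=\sum_{z:\,B(z)=\alpha}|h_i(z)|^2\,\kappa(\lambda_i,z).$$

By independence,

$$\mathbb E[Y\mid\alpha]=1-\prod_{z:\,B(z)=\alpha}\big(1-|h_i(z)|^2\kappa(\lambda_i,z)\big)\ge1-e^{-S}\ge\frac S{1+S}.$$

The Cauchy–Schwarz inequality then gives

$$(\mathbb ES)^2\le\mathbb EY\cdot\mathbb E[S+S^2].\tag{S5}$$

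*Upper bound for $S$.* Let $\beta=B(\lambda_i)$. Since $\kappa\le-\log(1-\kappa)$,

$$S\le\log\frac1{|B^\alpha(\lambda_i)|^2}=\log\frac1{|\varphi_\beta(\alpha)|^2}.$$

Because $|\beta|\le1/2$, the density of $w=\varphi_\beta(\alpha)$ is at most $\{(1+|\beta|)/(1-|\beta|)\}^2\le9$ times the uniform density on $\mathbb D$. Under the uniform law, $\log|w|^{-2}$ is a standard exponential variable. Therefore

$$\mathbb E[S+S^2]\le9(1+2)=27.\tag{S6}$$

*Lower bound for $\mathbb ES$.* The change of variables $\alpha=B(z)$ gives

$$\mathbb ES=\frac1\pi\int_{\mathbb D}|h_i(z)|^2\,\kappa(\lambda_i,z)\,|B'(z)|^2\,dA(z).$$

Now substitute $z=\varphi_{-\lambda_i}(w)$, and put $h=h_i\circ\varphi_{-\lambda_i}$ and $\widetilde B=B\circ\varphi_{-\lambda_i}$. Then

$$\mathbb ES=\frac1\pi\int_{\mathbb D}|h\widetilde B'|^2\,(1-|w|^2)\,dA(w).$$

For an analytic function $v=\sum_{j\ge0}v_jw^j$, define the norm

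$$\|v\|_*^2=\frac1\pi\int_{\mathbb D}|v|^2\log\frac1{|w|^2}\,dA=\sum_j\frac{|v_j|^2}{(j+1)^2}.$$

The series expansion gives two facts:

$$\frac1\pi\int_{\mathbb D}|v|^2(1-|w|^2)\,dA=\sum_j\frac{|v_j|^2}{(j+1)(j+2)}\ge\frac12\|v\|_*^2,\qquad\|v'\|_*^2=\|v\|_2^2-|v(0)|^2,$$

where $\|\cdot\|_2$ is the $L^2$ norm for normalized arc length on $\mathbb T$.

Put $x=\|h\|_2^2\le1$ and $t=|h(0)|^2\ge2^{-8}$. We have $|\widetilde B|=1$ on $\mathbb T$, $|\widetilde B|\le1$ in $\mathbb D$, and $|\widetilde B(0)|\le1/2$. Hence

$$\|h\widetilde B'\|_*\ge\|(h\widetilde B)'\|_*-\|h'\widetilde B\|_*\ge\sqrt{x-t/4}-\sqrt{x-t}\ge\frac{3t}8\ge2^{-10}.$$

It follows that $\mathbb ES\ge2^{-21}$. Combining this with (S5) and (S6) gives $\mathbb EY\ge2^{-42}/27\ge2^{-47}$. $\square$
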